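\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\aaa{\mathfrak a}\def\hhh{\mathfrak h}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Ind{\operatorname{Ind}}\def\Res{\operatorname{Res}}\def\Ad{\operatorname{Ad}}
\def\disc{\mathrm{disc}}\def\cusp{\mathrm{cusp}}
\def\bs{\backslash}\def\tild{\widetilde}\def\dual{\widehat}
\def\norm#1{\Vert #1\Vert}\def\sprod#1#2{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Base Change and Twisted Endoscopic Transfer for Almost All Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}: Let $G$ be any simply connected almost simple group over a number field, noncompact at infinity. We prove the weak Jacquet--Langlands transfer to the quasisplit form, weak cyclic base change in every degree, and the weak lift from $F_4$ to $E_6$, for almost all cusp forms on $G$. No local hypothesis is imposed. Among the cusp forms of a fixed level and $K_\infty$-type with spectral parameter at most $t$, only $O(t^{d-1}\log^At)$ can fail to transfer, where $d$ is the dimension of the symmetric space. At every sufficiently deep level the total number is $\gg t^d$.

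\medskip
\noindent\textbf{Keywords}: twisted trace formula, functoriality, base change, Weyl law, exceptional groups

\noindent\textbf{MSC}: 11F72 (primary), 11F70, 22E55 (secondary).

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The twisted trace formula was built to prove cases of Langlands' Functoriality. A pinned automorphism $\theta$ of a quasisplit group $R$ has a principal endoscopic group $H$, whose dual group consists of the $\theta$-fixed points of $\dual R$. Automorphic representations of any inner form $G$ of $H$ should transfer to $R$. For $\theta=1$ this is the Jacquet--Langlands transfer, and for a Galois automorphism it is cyclic base change. For the diagram automorphism of $E_6$ it is a lift from $F_4$ to $E_6$.

These transfers are known for general linear groups \cite{AC,Ba} and their twisted analogues for classical groups \cite{Ar13,Mok}. Gan, Shin and Takanashi \cite{GST} have recently treated triality. For general groups, Labesse \cite{La} proves cyclic base change for representations with Steinberg components. The stabilization of the twisted trace formula by M{\oe}glin and Waldspurger \cite{MW} holds for all groups, but it does not by itself give a transfer, because the terms of different endoscopic groups may cancel. In \cite{Ar13,GST} cancellation is excluded by first constructing the lifts from the smaller endoscopic groups. For groups such as $E_8$ those lifts are not available.

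The analytic study of the trace formula suggests another approach. Finis and Lapid \cite{FL16} proved the continuity of the geometric side. Parab \cite{Pa} extended their work to twisted spaces and proposed using the twisted formula to make endoscopy quantitative through a Weyl law. Counting results for self-dual representations of $GL(n)$ are due to Kala \cite{Ka} and Takanashi--Wakatsuki \cite{TW}. Here we use counting to \emph{prove} a transfer. Our main result, Theorem~\ref{main}, bounds the number of cusp forms on $G$ that fail to transfer to $R$, with a power saving over the Weyl law. It covers all inner forms and all cyclic degrees. It also covers Maass forms of level one, which have no local component that could separate the endoscopic terms.

There are two main steps. The first is an upper bound for the stable discrete distribution of an arbitrary quasisplit group, summed in absolute value over systems of Hecke eigenvalues (Theorem~\ref{stable}). This requires counting residual representations, which is possible because the real part of the infinitesimal character stays in a finite set (Theorem~\ref{count}). The second is to evaluate the two stabilized trace formulas at a single Archimedean element, chosen for each infinitesimal character so that the discrete spectrum of $G$ contributes with one sign (Lemma~\ref{regular}). No estimate on the continuous spectrum or on $L$-functions is needed.

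The principle that proper endoscopic terms have lower order in a family is not new: see \cite{MS,Da} for cohomological families, and \cite{Fe} for iterated endoscopy. Counting in unit balls of the spectral parameter goes back to \cite{DKV}.

We fall short of the full conjecture. We do not show that the exceptional set is empty, and we do not treat non-principal endoscopic groups. Since base changes form a thin set over the larger field, the result cannot be iterated in a solvable tower. We rely on \cite{MW}, whose hypothesis, the twisted weighted fundamental lemma, is established in the preprint \cite{HD}.

Section~\ref{sec:main} states the main theorem and deduces it from the two estimates, which are proven in Section~\ref{sec:proofs}. Section~\ref{sec:roots} proves a lemma on root systems, and Section~\ref{sec:app} gives the applications.

\section{Notation}

By restriction of scalars, all groups are taken over $\Q$. The letter $A$, as an exponent, denotes a constant that may change from line to line. Implied constants may depend on all fixed data, but never on $t$, $\mu$, $\nu$ or an automorphic representation. For a connected reductive group $L$ we use the following notation.

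\begin{itemize}
\item $\hhh_L^*=X^*(T)\otimes\R$, where $T$ is a maximal torus of $L_\C$. It carries the Weyl group $W_L$, the set of coroots $\Phi_L^\vee$ and an invariant norm.
\item An infinitesimal character of $L(\R)$ is the $W_L$-orbit of an element $\nu=\Re\nu+i\Im\nu$ with $\Re\nu,\Im\nu\in\hhh_L^*$. That of $\pi$, or of $\pi_\infty$, is $\nu_\pi$.
\item For a $W_L$-stable set $\Sigma\subset\hhh_L^*$ and $\mu\in\hhh_L^*$, $B(\Sigma,\mu)$ is the set of orbits with a representative satisfying $\Re\nu\in\Sigma$ and $\norm{\Im\nu-\mu}\le1$.
\item A \emph{subsystem} is a subset $\Psi\subset\Phi_L^\vee$ stable under its own reflections. We put
\[ \beta_\Psi(\mu)=\prod_{\alpha^\vee\in\Psi/\pm}(1+|\sprod\mu{\alpha^\vee}|),\qquad \beta_L=\beta_{\Phi_L^\vee},\qquad \ell(\mu)=\log(2+\norm\mu). \]
Note that $\beta_\Psi(\mu+\eta)\ll\beta_\Psi(\mu)(1+\norm\eta)^{|\Psi|}$.
\item $A_L$ is the identity component of the real points of the maximal split central torus, and $X_L=L(\Q)\bs L(\A)^1=A_LL(\Q)\bs L(\A)$. Multiplicities in the discrete and cuspidal parts of $L^2(X_L)$ are $m_\disc$ and $m_\cusp$.
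\item A \emph{central datum} is a central torus $C$ containing the maximal split central torus, together with a unitary character $\chi$ of $C(\Q)\bs C(\A)$. A set of strongly regular elements of $L(\R)$ is \emph{bounded} if its image in the space of semisimple classes of $(L/C)(\C)$ is relatively compact.
\item Characters of real groups, twisted or not, are regarded as functions on the strongly regular set. They are always \emph{normalized}, that is, multiplied by the square root of the absolute value of the Weyl discriminant. The normalized character of $\pi$ is $\Theta_\pi$.
\end{itemize}

The following objects are fixed throughout.

\begin{itemize}
\item $G$ is simply connected and almost $\Q$-simple, with $G(\R)$ noncompact. Its quasisplit inner form is $H$. We write $\hhh^*,W,\Phi^\vee$ for the objects attached to either group.
\item $R$ is a quasisplit simply connected semisimple group, $\theta$ is an automorphism of finite order preserving a rational pinning, and $\tild R=R\rtimes\theta$. We assume that $H$ is the principal endoscopic group of $\tild R$. This means that $\dual H=\dual R^{\hat\theta}$, compatibly with the Galois actions. The inclusion of $L$-groups is $\xi:{}^LG={}^LH\to{}^LR$. We also assume:
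\begin{equation}\label{star}
\text{no power of $\theta$ induces the nontrivial automorphism of a component of type $A_{2n}$.}
\end{equation}
\item $\aaa$ is the Lie algebra of a maximal split torus of $G_\R$, so that $\aaa^*\subset\hhh^*$. We put $r=\dim\aaa$. For a subsystem $\Psi$, $n(\Psi)$ is the number of pairs $\pm\alpha^\vee\in\Psi$ that are nonzero on $\aaa^*$. The symmetric space of $G(\R)$ has dimension $d=r+n(\Phi^\vee)$.
\item A subsystem of $\Phi^\vee$ is \emph{small} if it contains no irreducible component of $\Phi^\vee$. We put
\[ d'=r+\max\{n(\Psi):\Psi\text{ small}\}. \]
\item $\lambda\in\aaa^*$ is \emph{regular} if $\sprod\lambda{\alpha^\vee}\ne0$ for every coroot that is nonzero on $\aaa^*$.
\end{itemize}

An element of $\hhh^*\otimes\C$ that is dominant for $H$, with $\C$ ordered lexicographically, is also dominant for $R$. So $\xi$ is injective on infinitesimal characters, and we write $\nu$ for $\xi(\nu)$.

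\section{Preliminaries}

\subsection{Reduction theory}\label{reduction}
Let $P_0$ be a minimal parabolic subgroup of $L$, with simple roots $\Delta_0$, fundamental coweights $\varpi_\alpha^\vee$ and the usual map $H_0$. For $t_0$ sufficiently negative, put
\[ \mathfrak S=\{g\in L(\A)^1:\alpha(H_0(g))>t_0\text{ for all }\alpha\in\Delta_0\},\qquad Y=P_0(\Q)\bs\mathfrak S. \]
The map $Y\to X_L$ is onto, with fibers of bounded size. For large $T>0$, let $X_L^T$ be Arthur's truncation of $X_L$ at $T\sum_\alpha\varpi_\alpha^\vee$. Its complement is covered by the images of the sets
\[ Y_\alpha(T)=\{g\in Y:\alpha(H_0(g))\ge T\},\qquad\alpha\in\Delta_0; \]
see \cite[\S2.1]{FL16}. The case $P=L$ of \cite[Theorem 3.1]{FL16} gives, for each compact $U\subset L(\A)^1$,
\begin{equation}\label{FL}
\int_{X_L^T}\#\{\gamma\in L(\Q):x^{-1}\gamma x\in U\}\,dx\ll T^A.
\end{equation}

\subsection{The discrete part of the trace formula}
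For a group $L$ with central datum $(C,\chi)$, the discrete part is a finite sum $I^L=\sum_MI^{L,M}$ over semistandard Levi subgroups. The term $I^{L,L}$ is the trace on the discrete spectrum with character $\chi$. In general $I^{L,M}(f)$ is a fixed finite linear combination of the expressions
\[ \operatorname{trace}\big(M_P(w,0)\rho_P(f)\big),\qquad w\in W(M)_{\rm reg}. \]
Here $\rho_P$ is induced from the discrete spectrum of $M$ on which $C(\A)$ acts by $\chi$ and $A_M\cap L(\A)^1$ acts trivially. The operator $M_P(w,0)$ is unitary and commutes with $\rho_P$. The discrete part $I^{\tild R}$ has the same shape \cite[Chapter 14]{LW}. In particular it is a combination of twisted characters of $\theta$-stable automorphic representations of $R(\A)$.

Let $\tild L$ denote either $L$ or $\tild R$, and let $V$ be a sufficiently large finite set of places containing $\infty$. Write $I^{\tild L}_{\nu,c}$ for the part of $I^{\tild L}$ with infinitesimal character $\nu$ and Satake parameters $c=(c_p)_{p\notin V}$. It is a distribution on $\tild L(\Q_V)$.

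\begin{theorem}[{\cite[X.8.1]{MW}, \cite{HD}}]\label{MW}
We have
\begin{equation}\label{stab}
I^{\tild L}_{\nu,c}(f)=\sum_{L'}i(\tild L,L')\sum_{(\nu',c')\mapsto(\nu,c)}S^{L'}_{\nu',c'}(f^{L'}).
\end{equation}
The outer sum is over the finitely many relevant elliptic endoscopic data unramified outside $V$. The constants $i(\tild L,L')$ are positive, $f^{L'}$ is the transfer of $f$, and the distributions $S^{L'}_{\nu',c'}$ are stable. For a quasisplit group $L$, the principal term in \eqref{stab} is $S^L_{\nu,c}(f)$, and the identity is its inductive definition.
\end{theorem}

We use $L'$ also for the auxiliary group of the datum. It is quasisplit, and it has a central datum because the auxiliary data can be chosen unitary \cite[I.7.1]{MW}. We need two standard complements.

First, $\hhh_L^*$ (or $\hhh^*$, if $\tild L=\tild R$) embeds in $\hhh^*_{L'}$, and the coroots of $L'$ restrict to a subsystem $\Psi(L')$ of $\Phi_L^\vee$ (or $\Phi^\vee$; see Section~\ref{sec:roots}). The relation $\nu'\mapsto\nu$ means that
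\begin{equation}\label{shift}
\nu'=w\nu+\nu_{L'}
\end{equation}
for some $w$ in $W_L$ (or $W$). Here $\nu_{L'}$ is a fixed vector orthogonal to the coroots of $L'$.

Second, fix a test function $\phi$ at the finite places of $V$. For given $\nu$, only finitely many $c$ contribute. Each term of \eqref{stab} is then a finite combination of characters at the real place \cite[IV.3]{MW}. We write $I^{\tild L}_{\nu,c}(\phi;\delta)$ and $S^L_{\nu,c}(\phi;\gamma)$ for the resulting normalized functions. By the Weyl integration formula, \eqref{stab} becomes
\begin{equation}\label{point}
I^{\tild L}_{\nu,c}(\phi;\delta)=\sum_{L'}\ \sum_{(\nu',c')\mapsto(\nu,c)}\ \sum_{\gamma'}\Delta(\gamma',\delta)\,S^{L'}_{\nu',c'}(\phi^{L'};\gamma').
\end{equation}
Here $\gamma'$ runs over lifts to $L'(\R)$ of the boundedly many stable classes that correspond to $\delta$. The factor $\Delta$ is the transfer factor without $\Delta_{IV}$, multiplied by $i(\tild L,L')$ and by constants coming from measures. Since the data are unitary, $|\Delta(\gamma',\delta)|\asymp1$ on corresponding pairs.

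The correspondence of classes comes from a finite morphism, so $\gamma'$ stays bounded when $\delta$ does. For $\tild R$, boundedness refers to the norm of $\delta$ in $H$. For the principal datum there is exactly one $\gamma'$.

\section{The comparison}\label{sec:main}

\subsection{Statement of the main theorem}
Fix a compact open subgroup $K\subset G(\A_f)$ and an irreducible representation $\tau$ of a maximal compact subgroup $K_\infty$ of $G(\R)$. Take $V$ large enough for Theorem~\ref{MW}, and such that $K$ contains a product $K^V$ of hyperspecial subgroups outside $V$. Put
\[ N(t)=\sum_{\pi:\ \tau\subset\pi_\infty,\ \norm{\nu_\pi}\le t}m_\cusp(\pi)\dim\pi_f^K. \]
We say that $\pi$ \emph{transfers} if there is a $\theta$-stable automorphic representation $\Pi$ of $R(\A)$, unramified outside $V$, with
\[ \nu_\Pi=\nu_\pi,\qquad c_p(\Pi)=\xi(c_p(\pi))\quad\text{for every }p\notin V. \]
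When $\theta=1$ we also require $\Pi$ to lie in the discrete spectrum. Let $N_{\rm exc}(t)$ be the part of $N(t)$ coming from those $\pi$ that do not transfer. Let $N^{\rm reg}_{\rm exc}(t)$ be the part of $N_{\rm exc}(t)$ for which $\Im\nu_\pi$ is conjugate to a regular element of $\aaa^*$.

\begin{theorem}\label{main}
We have $d'\le d-1$, and for $t\ge2$,
\[ N^{\rm reg}_{\rm exc}(t)\ll t^{d'}\log^At,\qquad N_{\rm exc}(t)\ll(t^{d'}+t^{d-2})\log^At. \]
\end{theorem}

The proof is given in \S\ref{proofmain}.

\subsection{Some local results}
We use the reduction to real infinitesimal character \cite[Theorem 16.10]{Kn}, which holds for groups in Harish-Chandra's class. It says that every irreducible unitary representation of $L(\R)$ has the form
\begin{equation}\label{real}
\pi=\Ind_Q^{L(\R)}(\sigma\otimes e^{i\lambda}).
\end{equation}
Here $Q=M_QA_QN_Q$ is a real parabolic subgroup, $\lambda\in\aaa_Q^*$, and $\sigma$ is an irreducible unitary representation of $M_Q$ with real infinitesimal character. Thus $\Re\nu_\pi=\nu_\sigma$ and $\Im\nu_\pi=\lambda$.

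\begin{lemma}\label{charbound}
Let $\Sigma\subset\hhh_L^*$ be finite and $W_L$-stable, and let $\Omega\subset L(\R)$ be bounded. The irreducible unitary representations $\pi$ with $\Re\nu_\pi\in\Sigma$ satisfy $\sup_\Omega|\Theta_\pi|\ll1$. Each of them contains a member of a fixed finite set of $K_\infty$-types.
\end{lemma}

\begin{proof}
Only finitely many irreducible representations have a given infinitesimal character. So, up to conjugacy, finitely many pairs $(Q,\sigma)$ occur in \eqref{real}. The restriction of $\pi$ to $K_\infty$ does not depend on $\lambda$, which gives the second claim.

By the formula for induced characters, $\Theta_\pi(\gamma)$ is a sum of at most $|W_L|$ values of $\Theta_\sigma$, each multiplied by a number of modulus one. Normalized characters are locally bounded, by Harish-Chandra. The elements of $\Omega$ are conjugate, modulo $C(\R)$, into compact subsets of finitely many Cartan subgroups. Since $|\Theta_\pi|$ is invariant under $C(\R)$, the first claim follows.
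\end{proof}

\begin{lemma}\label{regular}
Let $\mathcal N$ be the set of infinitesimal characters of the irreducible unitary representations of $G(\R)$ that contain $\tau$.
\begin{enumerate}
\item For $\nu\in\mathcal N$, $\Re\nu$ lies in a fixed bounded set and $\Im\nu$ is conjugate into $\aaa^*$.
\item On the subset $\mathcal N^{\rm reg}$ where $\Im\nu$ is conjugate to a regular element, $\Re\nu$ lies in a fixed finite set.
\item For $\nu\in\mathcal N^{\rm reg}$ there are a strongly regular $\gamma_\nu\in G(\R)$ and a number $z_\nu$ with $|z_\nu|\gg1$ such that
\[ \Theta_\pi(\gamma_\nu)\in\{z_\nu,2z_\nu,3z_\nu,\dots\} \]
for \emph{every} irreducible unitary $\pi$ with $\nu_\pi=\nu$. The elements $\gamma_\nu$ lie in a fixed compact subset of the identity component of a Cartan subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The claim on $\Im\nu$ follows from \eqref{real}. Write a representation containing $\tau$ as a Langlands quotient. By Frobenius reciprocity its tempered datum contains one of finitely many types, so the real part of the infinitesimal character of this datum lies in a finite set. The real exponent is bounded because the matrix coefficients of a unitary representation are bounded.

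(2) Let $P=M\exp(\aaa)N$ be a minimal parabolic subgroup of $G(\R)$, so that $M$ is compact. Let $W(\aaa)$ be the restricted Weyl group. Suppose that $\pi$ is irreducible and unitary and that $\Im\nu_\pi$ is conjugate to a regular $\lambda\in\aaa^*$. Take $Q\supset P$ in \eqref{real}. Elements of $\aaa^*$ that are conjugate under $W$ are conjugate under $W(\aaa)$. Hence the parameter in \eqref{real} is regular, which forces $Q=P$. After conjugating,
\[ \pi=\Ind_P^{G(\R)}(\sigma\otimes e^{i\lambda}),\qquad\sigma\in\dual M. \]
If $\pi$ contains $\tau$, then $\sigma$ occurs in $\tau|_M$. This proves (2).

(3) Suppose that $\nu_\sigma+i\lambda$ and $\nu_{\sigma'}+i\lambda$ are conjugate by $w\in W$. Then $w$ fixes $\lambda$, so it lies in the Weyl group of $M^0$. Therefore all the $\sigma$ that arise from a given $\nu$ restrict on $M^0$ to multiples of one irreducible representation $\sigma_0$. (The restrictions are isotypic because $M$ lies in the connected group $Z_G(\aaa)(\C)$.) By (2), finitely many $\sigma_0$ occur as $\nu$ varies in $\mathcal N^{\rm reg}$.

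Let $\mathfrak t$ be a Cartan subalgebra of $\operatorname{Lie}M$. Let $\gamma=\exp(Z+X)$ be strongly regular, with $Z\in\mathfrak t$ and $X\in\aaa$. The formula for induced characters gives
\[ \Theta_\pi(\gamma)=\frac{\dim\sigma}{\dim\sigma_0}\cdot|D^M(\exp Z)|^{1/2}\sum_{w\in W(\aaa)}\operatorname{trace}\sigma_0\big(n_w^{-1}\exp(Z)n_w\big)\,e^{i\lambda(w^{-1}X)}. \]
Restrict $Z$ to a fixed small open set on which $|D^M(\exp Z)|\gg1$ and all these traces have real part at least $3/4$. Then choose $X$ so small, in terms of $\lambda$, that every summand has real part at least $1/2$. Strongly regular elements are dense, so we can take $\gamma_\nu$ of this form. Let $z_\nu$ be the expression that multiplies $\dim\sigma/\dim\sigma_0$.
\end{proof}

For base change the next lemma is in \cite[\S3.3]{La}.

\begin{lemma}\label{finite}
Let $K'$ be a sufficiently small compact open subgroup of $G(\Q_p)$, and let $h$ be the corresponding idempotent. There is $f\in C_c^\infty(\tild R(\Q_p))$ such that $f^H$ and $h^H$ have the same stable orbital integrals.
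\end{lemma}

\begin{proof}
The stable orbital integrals of $h^H$ vanish outside a small neighborhood of the class of $1$ in the space of semisimple classes. We multiply $h^H$ by the characteristic function of the preimage of such a compact open neighborhood. We may then regard it, through the exponential map, as a function on $\operatorname{Lie}H$.

Since $R$ is simply connected, $R^\theta$ is connected. It is quasisplit. For a $\theta$-stable maximal torus $T$ coming from the pinning, consider the isomorphism
\[ j:\operatorname{Lie}T^\theta\longrightarrow\operatorname{Lie}\big(T/(1-\theta)T\big)=\operatorname{Lie}T_H. \]
It matches the roots of $R^\theta$ and $H$ up to positive scalars, and it identifies the regular stable classes of the two Lie algebras. The nonstandard transfer theorem (\cite[1.7--1.8]{Wa}, with \cite{Ngo}) provides $\psi\in C_c^\infty(\operatorname{Lie}R^\theta(\Q_p))$ whose normalized stable orbital integral at $X$ equals that of $h^H\circ\exp$ at $jX$. For base change, $j$ is just a dilation. We cut off $\psi$ as we did $h^H$.

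By Harish-Chandra descent at $\theta$ \cite[I.4.1]{MW}, there is $f$ whose normalized orbital integral at $\exp(X)\theta$ equals that of $\psi$ at $X$ for small $X$, and whose other regular orbital integrals vanish. Two such elements $\exp(X)\theta$ and $\exp(X')\theta$ are conjugate, or stably conjugate, exactly when $X$ and $X'$ are so under $R^\theta$. The norm of $\exp(X)\theta$ is $\exp(jX)$.

Finally, the transfer factor of the principal datum is constant. Indeed $s=1$, the embedding is the standard one, and by \eqref{star} every restricted root is of type $R_1$ and comes from $H$. So $\Delta_I$, $\Delta_{II}$ and $\Delta_{III}$ are trivial \cite[\S\S4.2--4.4, 5.3]{KS}. A constant multiple of $f$ therefore has the required property.
\end{proof}

The following lemma is proven in Section~\ref{sec:roots}.

\begin{lemma}[Root Subsystem Lemma]\label{roots}
\leavevmode
\begin{enumerate}
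\item If $L'$ is a non-principal endoscopic datum of $G$ or of $\tild R$, then $\Psi(L')$ is small. So is $\Phi_M^\vee$, for every proper Levi subgroup $M$ of $G$ or of $H$.
\item If $\Psi$ is small, then $n(\Psi)<n(\Phi^\vee)$. Hence $d'\le d-1$.
\end{enumerate}
\end{lemma}

\subsection{Two estimates}
Both estimates concern an arbitrary connected reductive group $L$. They are proven in Section~\ref{sec:proofs}.

\begin{theorem}\label{count}
Fix a compact open subgroup $K$ of $L(\A_f)$, a $K_\infty$-type $\tau$, and a bounded $W_L$-stable set $\Sigma\subset\hhh_L^*$. For $\mu\in\hhh_L^*$,
\[ \sum_{\pi:\ \tau\subset\pi_\infty,\ \nu_\pi\in B(\Sigma,\mu)}m_\cusp(\pi)\dim\pi_f^K\ll\beta_L(\mu)\ell(\mu)^A. \]
If $\Sigma$ is finite, the same bound holds with $m_\disc$ in place of $m_\cusp$.
\end{theorem}

Given a test function $\phi$ at the finite places of $V$ and a bounded set $\Omega$, each on the appropriate group, put
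\[ \mathcal I^{L,M}(\nu)=\sum_c\sup_{\gamma\in\Omega}|I^{L,M}_{\nu,c}(\phi;\gamma)|,\qquad
\mathcal S^L(\nu)=\sum_c\sup_{\gamma\in\Omega}|S^L_{\nu,c}(\phi;\gamma)|. \]
For an endoscopic datum $L'$ of $L$ or of $\tild R$, put $\mathcal E^{L'}(\nu)=\sum_{\nu'\mapsto\nu}\mathcal S^{L'}(\nu')$.

\begin{theorem}\label{stable}
Fix a finite Weyl-stable set $\Sigma$, together with the functions $\phi$ and the sets $\Omega$. Let $w$ run over $W_L$, or over $W$ in the case of $\tild R$. Then
\begin{align}
\sum_{\nu\in B(\Sigma,\mu)}\mathcal I^{L,M}(\nu)&\ll\ell(\mu)^A\max_w\beta_M(w\mu),\label{b1}\\
\sum_{\nu\in B(\Sigma,\mu)}\mathcal S^L(\nu)&\ll\ell(\mu)^A\beta_L(\mu)\qquad(L\text{ quasisplit}),\label{b2}\\
\sum_{\nu\in B(\Sigma,\mu)}\mathcal E^{L'}(\nu)&\ll\ell(\mu)^A\max_w\beta_{\Psi(L')}(w\mu).\label{b3}
\end{align}
\end{theorem}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
The inequality $d'\le d-1$ is Lemma~\ref{roots}(2).

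\emph{Singular parameters.} The non-regular elements of $\aaa^*$ of norm at most $t$ are covered by $O(t^{r-1})$ unit balls with non-regular centers $\mu\in\aaa^*$. For these centers $\beta_G(\mu)\ll t^{d-r-1}$. By Lemma~\ref{regular}(1) and Theorem~\ref{count}, the $\pi$ with $\nu_\pi\notin\mathcal N^{\rm reg}$ contribute $O(t^{d-2}\log^At)$ to $N(t)$. It remains to bound $N^{\rm reg}_{\rm exc}(t)$.

\emph{Choice of test data.} Shrinking $K$ at the places of $V$ can only increase $N^{\rm reg}_{\rm exc}(t)$. So we may assume that $K=K^V\prod_{p\in V}K_p$, with each $K_p$ as in Lemma~\ref{finite}. Let $h$ be the idempotent of $\prod_{p\in V}K_p$. Let $f$ be the matching function on $\tild R$, so that $f^H$ and $h^H$ have the same stable orbital integrals.

Fix $\nu\in\mathcal N^{\rm reg}$, and let $\gamma=\gamma_\nu$ be as in Lemma~\ref{regular}(3). It corresponds to an element $\gamma_H$ in the identity component of a Cartan subgroup $T_H(\R)$ of $H(\R)$. By \cite[Lemma 3.3.B]{KS} there is a $\theta$-stable maximal torus $T$ of $R_\R$ with an admissible real isomorphism $T/(1-\theta)T\simeq T_H$. The image of $T(\R)$ in $T_H(\R)$ is open, so it contains $\gamma_H$. Thus $\gamma_H$ is the norm of a strongly regular $\delta\in\tild R(\R)$. As $\nu$ varies, $\gamma$ and $\delta$ stay bounded. We take the sets $\Omega$ large enough to contain all the elements that correspond to them.

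Let $E(\nu)$ be the sum of the following quantities:
\begin{itemize}
\item $\mathcal E^{L'}(\nu)$, formed with $h^{L'}$, for the non-principal data of $G$;
\item $\mathcal E^{L'}(\nu)$, formed with $f^{L'}$, for the non-principal data of $\tild R$;
\item $\mathcal I^{G,M}(\nu)$, formed with $h$, for $M\ne G$;
\item if $\theta=1$, also $\mathcal I^{H,M}(\nu)$, formed with $f$, for $M\ne H$.
\end{itemize}

\emph{The comparison at $\nu$.} Let $\mathcal C$ be the set of $c$ for which there is no representation $\Pi$ as in the definition of transfer with invariants $(\nu,\xi(c))$. This set is a union of fibers of $c\mapsto\xi(c)$. For $c\in\mathcal C$ the distribution $I^{\tild R}_{\nu,\xi(c)}$ vanishes if $\theta\ne1$. If $\theta=1$, it consists only of terms with $M\ne H$. We sum \eqref{point} for $\tild R$ over $\xi(\mathcal C)$ and isolate the principal datum. This gives
\[ \Big|\sum_{c\in\mathcal C}S^H_{\nu,c}(f^H;\gamma_H)\Big|\ll E(\nu). \]
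By stability we may replace $f^H$ by $h^H$. Summing \eqref{point} for $G$ over $\mathcal C$ now gives
\[ \Big|\sum_{c\in\mathcal C}I^{G,G}_{\nu,c}(h;\gamma)\Big|\ll E(\nu). \]
The sum on the left equals
\[ \sum_{\pi:\ \nu_\pi=\nu,\ c(\pi)\in\mathcal C}m_\disc(\pi)\dim\pi_f^K\ \Theta_{\pi_\infty}(\gamma). \]
By Lemma~\ref{regular}(3), each $\Theta_{\pi_\infty}(\gamma)$ is a positive integer multiple of $z_\nu$, and $|z_\nu|\gg1$. Therefore
\begin{equation}\label{key}
\sum_{\substack{\pi:\ \nu_\pi=\nu\\ \pi\text{ does not transfer}}}m_\disc(\pi)\dim\pi_f^K\ll E(\nu).
\end{equation}

\emph{Summation over $\nu$.} Let $\Sigma$ be the $W$-stable finite set given by Lemma~\ref{regular}(2). Cover the ball of radius $t$ in $\aaa^*$ by $O(t^r)$ unit balls with centers $\mu\in\aaa^*$. A Weyl conjugate of a small subsystem is small. So Theorem~\ref{stable} and Lemma~\ref{roots}(1) give
\[ \sum_{\nu\in B(\Sigma,\mu)}E(\nu)\ll\ell(\mu)^A\max_{\Psi\text{ small}}\beta_\Psi(\mu)\ll t^{d'-r}\log^At. \]
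Together with \eqref{key}, this yields $N^{\rm reg}_{\rm exc}(t)\ll t^{d'}\log^At$. \qed

\section{Proofs of Theorems \ref{count} and \ref{stable}}\label{sec:proofs}

\subsection{Mass in the cusps}
We keep the notation of Theorem~\ref{count} and \S\ref{reduction}.

\begin{lemma}\label{tight}
Let $\varphi$ be a $K$-fixed unit vector of type $\tau$ in an irreducible subspace of $L^2(X_L)$ with infinitesimal character $\nu\in B(\Sigma,\mu)$. Assume that $\varphi$ is cuspidal or that $\Sigma$ is finite. There is a constant $C_0$, independent of $\varphi$ and $\mu$, such that
\[ \int_{X_L^T}|\varphi|^2\ge\tfrac12\qquad\text{for }T=C_0\,\ell(\mu). \]
\end{lemma}

\begin{proof}
It suffices to make the $L^2$-norm of $\varphi$ small on each $Y_\alpha(T)$. Let $P=MN$ be the standard maximal parabolic subgroup attached to $\alpha$, and let $\varphi_P$ be the constant term.

We first bound $\varphi-\varphi_P$. Modulo $P_0(\Q)$, write $g\in\mathfrak S$ as $namk$, with $a\in A_{M_0}$ and $n,m,k$ in fixed compact sets. The function $u\mapsto\varphi(ug)$ is defined on $N(\Q)\bs N(\A)/K_N$, for a fixed compact open subgroup $K_N$. This is a compact connected manifold. For $Z\in\operatorname{Lie}N(\R)$ we have $\norm{\Ad(g_\infty^{-1})Z}\ll e^{-\alpha(H_0(g))}\norm Z$. We apply the Poincar\'e inequality on this manifold and integrate over $Y_\alpha(T)$. With $(Z_i)$ a basis of $\operatorname{Lie}L(\R)$, we obtain
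\begin{equation}\label{poincare}
\norm{\varphi-\varphi_P}_{L^2(Y_\alpha(T))}\ll e^{-T}\sum_i\norm{Z_i\varphi}_{L^2(X_L)}\ll e^{-T}(1+\norm\mu).
\end{equation}
The last step holds because $\varphi$ has a fixed $K_\infty$-type and Casimir eigenvalue $O(1+\norm\mu^2)$. This settles the cuspidal case.

Now assume that $\Sigma$ is finite. Put $a_s=\exp(s\varpi_\alpha^\vee)\in A_M$. On $L^2(P_0(\Q)N(\A)\bs\mathfrak S)$ define
\[ (\mathcal T\psi)(g)=\delta_P(a_1)^{-1/2}\psi(a_1g). \]
Then $\norm{\mathcal T^n\psi}$ is the norm of $\psi$ on the region $\alpha(H_0(g))>t_0+n$. So $\mathcal T$ is a contraction whose powers tend strongly to zero. In particular $\mathcal T-z$ is injective for $|z|\ge1$. The function $\varphi_P$ belongs to this space and has norm $O(1)$.

By the Harish-Chandra homomorphism, the function $s\mapsto\delta_P(a_s)^{-1/2}\varphi_P(a_sg)$ is annihilated by $\prod_{w\in W_L}(d/ds-\sprod{w\nu}{\varpi_\alpha^\vee})$. Hence
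\[ \prod_{w\in W_L}(\mathcal T-z_w)\,\varphi_P=0,\qquad z_w=e^{\sprod{w\nu}{\varpi_\alpha^\vee}}. \]
By injectivity we may delete the factors with $|z_w|\ge1$. Since $\Sigma$ is finite, the remaining $z_w$ satisfy $|z_w|\le e^{-\epsilon}$ for a fixed $\epsilon>0$. Reduce $z^n$ modulo the remaining product by Newton's interpolation formula. The divided differences of $z^n$ on the disc $|z|\le e^{-\epsilon}$ are $O(n^{|W_L|}e^{-\epsilon n})$, and so $\norm{\mathcal T^n\varphi_P}\ll n^{|W_L|}e^{-\epsilon n}$. Thus
\[ \norm{\varphi_P}_{L^2(Y_\alpha(T))}\ll e^{-\epsilon T/2}. \]
With \eqref{poincare}, this proves the lemma for $C_0$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{count}}
Choose an even nonnegative $g\in C_c^\infty(\hhh_L)$ of integral one, supported in the ball of radius $\epsilon$, such that $\hat g(\nu)=\int g(X)e^{\nu(X)}dX$ is nonnegative on $i\hhh_L^*$. For real $x,y$ we have $|\hat g(x+iy)-\hat g(iy)|\le e^{\epsilon\norm x}-1$. Also $\hat g(iy)\ge\cos\epsilon$ when $\norm y\le1$. Put
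\[ g_\mu(\nu)=\sum_{w\in W_L}\hat g(w\nu-i\mu). \]
If $\epsilon$ is small in terms of $\Sigma$, then $\Re g_\mu\ge1/2$ on $B(\Sigma,\mu)$.

Write $L(\R)^1=L(\R)\cap L(\A)^1$, and let $P_\tau$ be the projection onto the type $\tau$. The tempered representations of $L(\R)^1$ that contain $\tau$ lie in finitely many families induced from discrete series. On each family, with continuous parameter $\lambda$, Harish-Chandra's explicit formula \cite{HC} bounds the Plancherel density by a multiple of $\beta_L(\lambda)$. Since $\hat g$ decays rapidly in imaginary directions,
\begin{equation}\label{planch}
\int|g_\mu(\nu_\pi)|^2\operatorname{rank}(P_\tau)\,d\pi\ll\beta_L(\mu),
\end{equation}
where $d\pi$ is the Plancherel measure.

Take an approximate identity on $L(\R)^1$, project it on both sides to the type $\tau$, and apply Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar83} with the multiplier $g_\mu$. The resulting functions are supported in a compact set independent of $\mu$. By \eqref{planch} and dominated convergence they converge in $L^2$, and hence in $L^1$. The limit $k_\infty$ satisfies
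\[ \pi(k_\infty)=g_\mu(\nu_\pi)P_\tau\quad\text{for all irreducible unitary }\pi,\qquad\norm{k_\infty}_2^2\ll\beta_L(\mu). \]
Let $k$ be the product of $k_\infty$ with the idempotent of $K$. It is supported in a fixed compact set $U$.

Let $\varphi_1,\dots,\varphi_J$ be orthonormal vectors as in Lemma~\ref{tight}. Each is an eigenvector of convolution by $k$, with eigenvalue of modulus at least $1/2$. The inequalities of Bessel and Cauchy--Schwarz give
\[ \frac14\sum_j|\varphi_j(x)|^2\le\int_{X_L}\Big|\sum_{\gamma\in L(\Q)}k(x^{-1}\gamma y)\Big|^2dy\le\norm k_2^2\cdot\#\{\gamma:x^{-1}\gamma x\in UU^{-1}\}. \]
Integrate over $X_L^T$ with $T=C_0\ell(\mu)$. Lemma~\ref{tight} and \eqref{FL} give $J\ll\beta_L(\mu)\ell(\mu)^A$. Each $\pi$ in the sum supplies at least $m(\pi)\dim\pi_f^K$ such vectors, where $m$ is $m_\cusp$ or $m_\disc$ as appropriate. The theorem follows. \qed

\subsection{Proof of Theorem~\ref{stable}}
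We begin with \eqref{b1}. After twisting by a fixed unitary character of $L(\A)/L(\A)^1$, we may assume that $\chi$ is trivial on $A_L$. This moves $\mu$ by a fixed vector orthogonal to the coroots, which is harmless. Let $K$ be a compact open subgroup, hyperspecial outside $V$, under which $\phi$ is bi-invariant.

The operators $M_P(w,0)$ are unitary. So the coefficient of an irreducible character in $I^{L,M}$ is bounded by a constant times its multiplicity in $\rho_P$. Consider one discrete representation $\sigma$ of $M(\A)$ for which $\Ind\sigma_\infty$ has infinitesimal character in $B(\Sigma,\mu)$. We make three observations.
\begin{itemize}
\item By Lemma~\ref{charbound}, the character of each constituent of $\Ind\sigma_\infty$ is $O(1)$ on $\Omega$.
\item There are $O(1)$ constituents. Indeed each contains one of finitely many $K_\infty$-types. These have bounded multiplicity in $\Ind\sigma_\infty$, by Frobenius reciprocity and the fact that a type occurs in an irreducible representation with multiplicity at most its dimension.
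\item We have $\dim(\Ind\sigma_f)^K\ll\dim\sigma_f^{K_M}$ for a fixed compact open subgroup $K_M$, because $P(\A_f)\bs L(\A_f)/K$ is finite.
\end{itemize}
Hence $\sigma$ contributes $O(m_\disc(\sigma)\dim\sigma_f^{K_M})$ to the left side of \eqref{b1}. The infinitesimal character of $\sigma$ lies in the set $B(\Sigma,w\mu)$ for $M$, for some $w\in W_L$. By Lemma~\ref{charbound} for $M$, the representation $\sigma_\infty$ contains one of finitely many types. So \eqref{b1} follows from the second part of Theorem~\ref{count}, applied to $M$.

Next, \eqref{b2} for the group $L'$ implies \eqref{b3} for the datum $L'$. Indeed, by \eqref{shift}, the $\nu'$ that occur have real part in a fixed finite set. Their imaginary part is within $O(1)$ of some $w\mu+\Im\nu_{L'}$. We cover these regions by $O(1)$ unit balls and use
\[ \beta_{L'}(w\mu+\Im\nu_{L'})=\beta_{\Psi(L')}(w\mu). \]

Finally we prove \eqref{b2}, for all $\phi$, $\Omega$ and $\Sigma$, by induction on the number of roots of $L$. A non-principal endoscopic datum of $L$ has fewer roots than $L$. By \eqref{point},
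\[ \mathcal S^L(\nu)\ll\sum_M\mathcal I^{L,M}(\nu)+\sum_{L'\ne L}\mathcal E^{L'}(\nu), \]
where the last terms are formed with the fixed functions $\phi^{L'}$ and suitable bounded sets. The first sum is controlled by \eqref{b1}. The second is controlled by \eqref{b3}, which holds by induction. Since $\beta_\Psi(w\mu)\le\beta_L(\mu)$ for every subsystem $\Psi$, we obtain \eqref{b2}. \qed

\section{Root Subsystem Lemma}\label{sec:roots}

\subsection{Proof of part (1)}
The case of $G$ is the case $\theta=1$, so we consider $\tild R$. Up to equivalence, an endoscopic datum is attached to an element $s\hat\theta$ with $s$ in the pinned torus $\dual T$. For a root $\alpha$ of $\dual R$, let $N\alpha$ be the sum of its $\hat\theta$-orbit. By \eqref{star} and \cite[\S1.3]{KS}, the roots of the connected centralizer of $s\hat\theta$ are the restrictions to $\dual T^{\hat\theta}$ of those $\alpha$ with $(N\alpha)(s)=1$. For $s=1$ these are the roots of $\dual H$, that is, the elements of $\Phi^\vee$. So $\Psi(L')$ is a subsystem of $\Phi^\vee$.

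Suppose that $\Psi(L')$ contains an irreducible component. The Galois action attached to $L'$ preserves $\Psi(L')$, and it differs from the action attached to $H$ by elements of $W$. Since $H$ is almost $\Q$-simple, this action is transitive on the components. Hence $\Psi(L')=\Phi^\vee$, and $(N\alpha)(s)=1$ for all simple $\alpha$.

The group $\dual R$ is adjoint. So $\dual T$ is a product of copies of $\C^\times$ indexed by the simple roots, and $\hat\theta$ permutes the factors. It follows that $s=u^{-1}\hat\theta(u)$ for some $u\in\dual T$, and we may assume that $s=1$. As $\dual R$ has trivial center, the image of the datum in ${}^LR$ then centralizes $\hat\theta$. It therefore equals ${}^LH$, and the datum is principal.

For a Levi subgroup $M$ defined over $\Q$, the set of simple roots of $M$ is Galois stable. If it contains a component it contains all of them, and $M$ is not proper. \qed

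\subsection{Proof of part (2)}
Since $G(\R)$ is noncompact, there is a component $\Phi_0^\vee$ in which the set $\Xi$ of coroots that are nonzero on $\aaa^*$ is nonempty. Suppose that $n(\Psi)=n(\Phi^\vee)$, so that $\Xi\subset\Psi$.

The span of $\Xi$ is stable under the reflections in elements of $\Xi$. It is also stable under the other reflections of $\Phi_0^\vee$, because these fix $\aaa^*$ and so permute $\Xi$. By irreducibility, $\Xi$ spans the same space as $\Phi_0^\vee$.

Let $b\in\Phi_0^\vee\smallsetminus\Xi$, and choose $a\in\Xi$ not orthogonal to $b$. Then $s_a(b)=b-ka$ with $k\ne0$, so $s_a(b)\in\Xi$. Hence $b=s_a(s_a(b))\in\Psi$. Thus $\Psi$ contains $\Phi_0^\vee$ and is not small. \qed

\section{Applications}\label{sec:app}

Labesse and M\"uller \cite[Theorem 1.1]{LM} prove that $N(t)\gg t^d$ for every $\tau$, once $K$ is sufficiently small. If $G$ is split over $\Q$ and $\tau$ is trivial, the same holds for every $K\subset G(\hat{\mathbb Z})$, including level one \cite[Theorem 1.1]{FL21}. In both cases Theorem~\ref{main} gives
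\[ \frac{N_{\rm exc}(t)}{N(t)}\ll\frac{\log^At}{t}. \]
This is the meaning of ``almost all'' below.

\begin{corollary}
Let $G_1$ be an absolutely almost simple, simply connected group over a number field $F$, with $G_1(F\otimes\R)$ noncompact. Let $G_1^*$ be its quasisplit inner form, and let $E/F$ be a cyclic extension of any degree. Almost all cuspidal representations of $G_1(\A_F)$ have
\begin{enumerate}
\item a weak Jacquet--Langlands transfer to the discrete spectrum of $G_1^*(\A_F)$;
\item a weak base change to a $\operatorname{Gal}(E/F)$-stable automorphic representation of $G_1^*(\A_E)$;
\item if $G_1$ has type $F_4$, a weak lift to an automorphic representation of the split simply connected group of type $E_6$ over $F$, stable under the diagram automorphism.
\end{enumerate}
Each transfer is compatible with infinitesimal characters and with all Satake parameters outside a fixed finite set of places.
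\end{corollary}

\begin{proof}
Take $G=\Res_{F/\Q}G_1$. For (1), take $R=H$ and $\theta=1$. For (2), take $R=\Res_{E/\Q}(G_1^*)_E$, with $\theta$ induced by a generator of $\operatorname{Gal}(E/F)$. The group generated by $\theta$ permutes the components freely, so \eqref{star} holds, and $\xi$ is the base change homomorphism. For (3), take $R=\Res_{F/\Q}E_6$ with its pinned involution.
\end{proof}

\begin{remark}
For regular parameters the saving is much larger than one power of $t$. If $G$ is split over $\Q$, then $d'-r$ is the largest number of positive roots in a proper subsystem. The classification of subsystems gives the following values.
\[
\begin{array}{c|ccccc}
G&G_2&F_4&E_6&E_7&E_8\\\hline
\text{a largest proper subsystem}&A_2&B_4&D_5&E_6&E_7+A_1\\
d&8&28&42&70&128\\
d'&5&20&26&43&72
\end{array}
\]
For example, $E_8(\mathbb Z)$ has $\asymp t^{128}$ Maass cusp forms with parameter at most $t$. All but $O(t^{126}\log^At)$ of them have regular parameter. Among the regular ones, at most $O(t^{72}\log^At)$ can fail to have a base change to a given cyclic field.
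\end{remark}

\end{document}
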